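\documentclass{elsart}
\usepackage{amsmath,amssymb,amsfonts}

\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\GF}{\mathrm{GF}}
\newcommand{\RM}{\mathrm{RM}}
\newcommand{\Tr}{\mathrm{Tr}}

\begin{document}
\begin{frontmatter}
\title{$Z_4$-linear Kerdock-like and Preparata-like codes, and planar
functions in characteristic two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
If $N=4^k\geq 16$, then every $Z_4$-linear Kerdock-like
$(N,N^2,(N-\sqrt N)/2)$-code and every $Z_4$-linear Preparata-like
$(N,2^N/N^2,6)$-code comes from a commutative semifield of order $N/2$.
In each family, the equivalence classes correspond one-to-one to the classes
of such semifields under isotopy and Knuth's twist. We deduce this from the
following theorem: if $2^m$ functions $Z_2^m\to Z_4$ have bent pairwise
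differences, then these differences are quadratic. The theorem also gives the
Dembowski--Ostrom conjecture in characteristic two: every planar function on
$\GF(2^m)$ has algebraic degree at most $2$. Hence a projective plane of even
order $n$ with an abelian collineation group of order $n^2$ is a translation
plane or the dual of one.
\end{abstract}
\begin{keyword}
Kerdock Codes \sep Preparata Codes \sep $Z_4$-Linear Codes \sep
Planar Functions \sep Semifields
\end{keyword}
\end{frontmatter}

\section{Introduction}

The theory of $Z_4$-linear codes began with the discovery that the Kerdock
code, and a code with the parameters of the Preparata code, are Gray images of
linear codes over the integers modulo $4$ \cite{Nech,Z4}. This raised the
problem of finding all $Z_4$-linear codes with given classical parameters.
For Hadamard and extended perfect codes it was solved by Krotov \cite{Kr01}
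(see also \cite{PRV}, and \cite{Bhu} for Hadamard codes over larger rings).

This paper treats the two original families, the Kerdock-like and the
Preparata-like codes. Calderbank, Cameron, Kantor and Seidel \cite{CCKS}
constructed quaternary codes with the Kerdock parameters from symplectic
spreads. Their codes consist of $Z_4$-valued quadratic functions, and the
linear ones correspond to commutative semifields \cite{Kan03}. Kantor and
Williams \cite{KW} found large numbers of nonequivalent examples. For
arbitrary $Z_4$-linear Kerdock-like and Preparata-like codes, Borges, Phelps,
Rif\`a and Zinoviev \cite{BPRZ} computed the ranks and the kernels. It was not
known whether all these codes come from semifields.

The same question arises in finite geometry. Dembowski and Ostrom \cite{DO}
asked whether every planar function on a field of odd order is quadratic. This
is false in characteristic $3$ \cite{CM} and open for larger primes. In
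characteristic $2$, a function $F$ on $\GF(2^m)$ is called {\it planar} (or
pseudo-planar) if
\begin{equation}\label{eq:planar}
x\mapsto F(x+a)+F(x)+ax \quad\mbox{is a bijection for every } a\neq0 .
\end{equation}
Zhou \cite{Zhou} introduced this definition to describe the abelian
$(n,n,n,1)$ relative difference sets with even $n$, whose groups were
determined by Ganley \cite{Gan}. Schmidt and Zhou \cite{SZ} characterized
these functions in terms of codes over $Z_4$. The existence of a nonquadratic
planar function, which would give a plane that is not a translation plane, is
posed as an open problem in \cite[Problem~1]{Zhou} and
\cite[Problem~8.2]{PSZ}. It had been excluded in special cases, for instance
for monomials of degree at most $2^{m/4}$ \cite{MZ}.

We answer both questions. Every $Z_4$-linear Kerdock-like or Preparata-like
code comes from a commutative semifield (Theorem~\ref{th:linear}), and we
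determine when two semifields give equivalent codes
(Theorem~\ref{th:count}). Every planar function in characteristic $2$ is
quadratic (Theorem~\ref{th:planar}). For the Kerdock parameters linearity can
be weakened: the construction of \cite{CCKS} gives every quaternary code with
these parameters that is a union of cosets of a linear Hadamard code
(Theorem~\ref{th:cosets}).

All these results rest on Theorem~\ref{th:main}, which is proved by reducing a
Gram matrix modulo $1+i$. Divisibility of character sums is a familiar tool in
this area. For example, it gives a degree bound for planar functions in odd
characteristic \cite{BB}, and reduction modulo a prime ideal was recently used
to classify the planes with another type of abelian collineation group
\cite{LS}. The new point here is that the Gram matrix stays invertible after
the reduction, and that this allows divisibility conditions to be multiplied.

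\section{Main definitions and facts}

A binary {\it $(N,K,d)$-code} is a set of $K$ words of $E^N=Z_2^N$ at mutual
Hamming distances at least $d$. Two binary codes are {\it equivalent} if an
isometry of $E^N$, that is, a coordinate permutation followed by a
translation, maps one onto the other.

A {\it quaternary code} is a nonempty subset of $Z_4^n$. We call it
{\it linear} if it is a subgroup, and then $\cC^\perp$ denotes its dual with
respect to the usual inner product modulo $4$. Words are regarded as functions
$c:X\to Z_4$ on a set $X$ of $n$ coordinates; ${\bf 1}$ and ${\bf 2}$ are
constant words. The Lee weights of $0,1,2,3$ are $0,1,2,1$, and an
{\it $(n,K,d)_4$-code} is a set of $K$ words at mutual Lee distances at least
$d$. A {\it monomial map} $\mu$ changes the signs of some coordinates and then
permutes the coordinates. Codes $\cC$ and $\cC'$ are {\it equivalent} if
$\cC'=\mu(\cC)+a$ for a monomial map $\mu$ and a word $a$. If both codes are
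linear, then $a\in\cC'$, so one can take $a=0$.

The {\it Gray map} $\phi$ replaces the symbols $0,1,2,3$ by $00,01,11,10$. It
is an isometry from $Z_4^n$ onto $E^N$, where $N=2n$ \cite{Z4}. We index the
binary coordinates by $X\times Z_2$ and call the sets $\{(x,0),(x,1)\}$
{\it pairs}. A binary code is {\it $Z_4$-linear} if, up to a coordinate
permutation, it is the Gray image of a linear quaternary code.

The eight isometries of $E^2$ correspond to the maps $z\mapsto\pm z+a$ of
$Z_4$, and $z\mapsto z+1$ corresponds to
$(\beta,\gamma)\mapsto(\gamma,\beta+1)$. This gives the following.

\begin{lem}\label{lem:pairs}
Under $\phi$, the maps $c\mapsto\mu(c)+a$ correspond exactly to the isometries
of $E^N$ whose coordinate permutation takes pairs to pairs. For the map
$c\mapsto c+a$, this permutation is $(x,y)\mapsto(x,\,y+a(x)\bmod 2)$.
\end{lem}

Let $i=\sqrt{-1}$ and $\pi=1+i$. For a word $c$ put
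\[
\sigma(c)=\sum_{x\in X}i^{c(x)},\qquad
t(c)=2\,\mathrm{Re}\,\sigma(c)=N-2\,wt_L(c),
\]
where $wt_L$ is the Lee weight. Since $\pi$ is the only prime of
$\mathbb Z[i]$ dividing $2$,
\begin{equation}\label{eq:norm}
z\in\mathbb Z[i],\ |z|^2=2^m \quad\Longrightarrow\quad
z\in\{\pm\pi^m,\pm i\pi^m\}.
\end{equation}

Let $X=Z_4^{r_1}\times Z_2^{r_2}$ and $n=|X|$. The code $\cH^{r_1,r_2}$
consists of the functions $a+\lambda(x)$, where $a\in Z_4$ and
$\lambda:X\to Z_4$ is a homomorphism. The $n$ functions $i^{\lambda}$ are
exactly the characters of $X$.

\begin{lem}{\rm\cite{Kr01,PRV}}\label{lem:had}
Every linear $(n,4n,n)_4$-code is equivalent to some $\cH^{r_1,r_2}$.
\end{lem}

A function $f:X\to Z_4$ is {\it bent} if $|\sigma(f+\lambda)|^2=n$ for every
homomorphism $\lambda$. Equivalently,
\begin{equation}\label{eq:auto}
\sum_{x\in X}i^{f(x+a)-f(x)}=0\quad\mbox{for every }a\neq0 .
\end{equation}

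Let $N=4^k\geq16$. A {\it Kerdock-like code} is a binary
$(N,N^2,(N-\sqrt N)/2)$-code closed under complementation. A
{\it Preparata-like code} is a binary $(N,2^N/N^2,6)$-code in which all
distances are even. The next lemma is known in substance (cf.~\cite{Z4,BPRZ});
we prove it in the form we need.

\begin{lem}\label{lem:dual}
Let $2n=N=4^k\geq16$, let $\cK\subset Z_4^n$ be linear, and let
$\cP=\cK^\perp$.\\
{\rm a)} The code $\phi(\cK)$ is Kerdock-like if and only if $\phi(\cP)$ is
Preparata-like.\\
{\rm b)} In this case $\cK$ contains a linear $(n,4n,n)_4$-code.
\end{lem}

\begin{pf}
a) The two conditions on the cardinality are equivalent. Moreover,
$\phi(\cK)$ is closed under complementation if and only if ${\bf 2}\in\cK$,
that is, if and only if all Lee weights in $\cP$ are even. Assume all this; it
remains to compare the minimum distances.

We have $t(c)=\sum_s i^{c\cdot s}$, where $s$ runs over the $N$ words of Lee
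weight $1$. So $t(c)^j$ is the sum of $i^{c\cdot w}$ over the ends $w$ of all
walks of length $j$ from $0$. By the Gray map, these are walks in the
$N$-cube. Averaging over $c\in\cK$ counts the walks that end in $\cP$. If
$\cP$ has $A_j$ words of weight $j$, this gives
\begin{align*}
\sum_{c\in\cK}t(c)^2&=N^2(N+2A_2),\\
\sum_{c\in\cK}t(c)^4&=N^2\bigl(3N^2-2N+(12N-16)A_2+24A_4\bigr).
\end{align*}
Since $t(0)=N$ and $t({\bf2})=-N$, it follows that
\begin{equation}\label{eq:mom}
\sum_{c\in\cK\setminus\{0,{\bf2}\}}t(c)^2\bigl(t(c)^2-N\bigr)
=N^2\bigl((10N-16)A_2+24A_4\bigr).
\end{equation}
If $\phi(\cK)$ is Kerdock-like, then no term on the left is positive. Hence
$A_2=A_4=0$, so that $\phi(\cP)$ is Preparata-like, and
\begin{equation}\label{eq:weights}
t(c)\in\{0,\pm\sqrt N\}\quad\mbox{for all }c\in\cK\setminus\{0,{\bf2}\}.
\end{equation}

Conversely, let $\phi(\cP)$ be Preparata-like. Of the $N^2/2$ odd cosets of
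$\cP$, exactly $N$ contain a word of weight $1$, and these contain no word of
weight $3$. In any other coset the words of weight $3$ have disjoint binary
supports, so there are at most $(N-1)/3$ of them. As
$\binom N3=(N^2/2-N)(N-1)/3$, equality holds in each of these odd cosets.
There are $3N-2$ walks of length $3$ to a word of weight $1$, and $6$ to a
word of weight $3$. Therefore, for $c\in\cK$,
\[
t(c)^3=N\,t(c)+2(N-1)\sum_w i^{c\cdot w},
\]
where $w$ runs over representatives of the odd cosets. The last sum is zero
unless $c\in\{0,{\bf2}\}$. So (\ref{eq:weights}) holds, and $\phi(\cK)$ is
Kerdock-like.

b) By (\ref{eq:weights}) and $\sum t(c)^2=N^3$, exactly $2N-2$ words of $\cK$
have $t(c)=0$. Consider the graph on the $N^2/2$ sets
$\{c,c+{\bf2}\}\subset\cK$ in which $c$ and $c'$ are adjacent when
$t(c-c')=0$. It is regular of degree $N-1$; let $A$ be its adjacency matrix.
To a vertex $c$ assign the vector $(v_av_b)_{a<b}$, where
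$v=(-1)^{\phi(c)}\in\mathbb R^N$. The Gram matrix of these vectors has entries
$(t(c-c')^2-N)/2$, so it equals $\frac N2((N-1)I-A)$. Its rank is at most
$\binom N2=N^2/2-N/2$. Thus the graph has at least $N/2$ components. Each has
at least $N$ vertices, so all of them are cliques. Hence
$\{c\in\cK:t(c)\in\{0,\pm N\}\}$ is closed under subtraction. It has $2N=4n$
words and minimum weight $n$. \qed
\end{pf}

\section{Construction}

We recall the construction of \cite{CCKS} and its connection with semifields
\cite{Kan03,KW}. Let $V=Z_2^m$, $n=2^m$ and $\cH=\cH^{0,m}$. A function
$f:V\to Z_4$ is {\it quadratic} if
\begin{equation}\label{eq:quad}
f(x+y)-f(x)-f(y)+f(0)=2B_f(x,y)
\end{equation}
for a symmetric bilinear form $B_f:V\times V\to Z_2$. The quadratic functions
form a group, and $f\mapsto B_f$ is a homomorphism with kernel $\cH$. If the
coordinates $x_s$ are read as $0,1\in Z_4$, then
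\begin{equation}\label{eq:anf}
a_0+\sum_s a_sx_s+2\sum_{s<s'}a_{ss'}x_sx_{s'}
\end{equation}
is quadratic, and the matrix of its form has entries $a_s$ and $a_{ss'}$
modulo $2$. So every symmetric form occurs, and (\ref{eq:anf}) lists all
quadratic functions. By (\ref{eq:auto}), a quadratic $f$ is bent if and only
if $B_f$ is nondegenerate. Putting $y=x$ in (\ref{eq:quad}) we get
\begin{equation}\label{eq:res}
f(x)\equiv f(0)+B_f(x,x)\pmod 2 .
\end{equation}

A {\it symmetric spread set} is a set $\Sigma$ of $n$ symmetric bilinear forms
on $V$ with nondegenerate pairwise differences. Such sets describe the
symplectic spreads of $V\oplus V$. Put
\[
\cK(\Sigma)=\{f:V\to Z_4\ :\ f\mbox{ is quadratic},\ B_f\in\Sigma\}.
\]
This code is a union of $n$ cosets of $\cH$. It is linear if and only if
$\Sigma$ is closed under addition.

A {\it commutative presemifield} $S=(V,\circ)$ is given by a symmetric
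bilinear product $V\times V\to V$ without zero divisors. The forms
$b\cdot(x\circ y)$, $b\in V$, make up an additively closed symmetric spread
set $\Sigma(S)$, because $x\circ V=V$ for $x\neq0$. Every additively closed
symmetric spread set $\Sigma$ arises in this way. Indeed, take a basis
$B_1,\dots,B_m$ of $\Sigma$ and put $x\circ y=(B_1(x,y),\dots,B_m(x,y))$. For
$x\neq0$ the $n$ functionals $B(x,\cdot)$, $B\in\Sigma$, are distinct, so
$x\circ y=0$ only for $y=0$. Define
\[
\cK(S)=\cK(\Sigma(S)),\qquad \cP(S)=\cK(S)^\perp,
\]
\[
K(S)=\phi(\cK(S)),\qquad P(S)=\phi(\cP(S)).
\]

\begin{prop}{\rm\cite{CCKS}}\label{pr:constr}
Let $m\geq3$ be odd. Then\\
{\rm a)} $\cK(\Sigma)$ is an $(n,4n^2,n-\sqrt{n/2})_4$-code, and its words
$f,g$ are at distance $0$, $n$ or $2n$ if and only if $f-g\in\cH$;\\
{\rm b)} $K(S)$ is Kerdock-like and $P(S)$ is Preparata-like.
\end{prop}

\begin{pf}
The words of $\cH$ have weights $0$, $n$, $2n$. If $f-g\notin\cH$, then $f-g$
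is bent, and $\mathrm{Re}\,\sigma(f-g)=\pm\sqrt{n/2}$ by (\ref{eq:norm}). This
proves a), and b) follows by Lemma~\ref{lem:dual}. \qed
\end{pf}

\section{Families of functions with bent differences}

In this section $m\geq1$ may be odd or even.

\begin{thm}\label{th:main}
Let $X=Z_4^{r_1}\times Z_2^{r_2}$ have order $n=2^m$. Let
$f_1,\dots,f_n:X\to Z_4$ be such that $f_j-f_k$ is bent whenever $j\neq k$.
Then\\
{\rm a)} $r_1=0$, that is, $X=Z_2^m$;\\
{\rm b)} all the functions $f_j-f_k$ are quadratic.
\end{thm}

Let $R$ be the ring of fractions $z/d$, where $z\in\mathbb Z[i]$ and $d$ is an
odd integer. It is a local ring with maximal ideal $\pi R$ and residue field
$Z_2$. For a function $g:X\to\mathbb Q(i)$ define the $n\times n$ matrix
$M(g)$ by
\[
M(g)_{jk}=\pi^{-m}\sum_{x\in X}g(x)\,i^{f_j(x)-f_k(x)} .
\]
Let $\cA$ be the $R$-module of all $g$ for which the entries of $M(g)$ lie
in $R$.

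\begin{lem}\label{lem:ring}
{\rm a)} The module $\cA$ contains $1$ and $(\chi-1)/\pi$ for every character
$\chi$ of $X$.\\
{\rm b)} The module $\cA$ is closed under pointwise multiplication.
\end{lem}

\begin{pf}
Let $\chi$ be a character. If $j\neq k$, then $M(\chi)_{jk}$ is a power of
$i$, by bentness and (\ref{eq:norm}). Every power of $i$ is congruent to $1$
modulo $\pi$. A diagonal entry of $M(\chi)$ is $0$ or $2^m/\pi^m$, so it is
divisible by $\pi$. Hence, with $J$ the all-one matrix,
\begin{equation}\label{eq:JI}
M(\chi)\equiv J-I\pmod\pi\quad\mbox{for every character }\chi .
\end{equation}
In particular $M(\chi-1)\equiv0\pmod\pi$, which proves a).

Since $n$ is even, $(J-I)^2=(n-2)J+I\equiv I\pmod\pi$. So $\det M(1)$ is a
unit of $R$, and $M(1)^{-1}$ has entries in $R$. Let $\Psi$ be the square
matrix $(i^{f_j(x)})_{j,x}$, let $\Psi^*$ be its conjugate transpose, and let
$D_g$ be the diagonal matrix with entries $g(x)$. Then
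$M(g)=\pi^{-m}\Psi D_g\Psi^*$. As $M(1)$ is invertible, so is $\Psi$, and
therefore
\[
M(gh)=M(g)\,M(1)^{-1}M(h).
\]
This proves b). \qed
\end{pf}

\begin{pf*}{Proof of Theorem~\ref{th:main}.}
By Lemma~\ref{lem:ring}, the ring $\cA$ contains $(\chi-\omega)/\pi$ for every
character $\chi$ and every $\omega\in\{\pm1,\pm i\}$.

a) Take a faithful character of each cyclic factor of $X$. Call those of order
$4$ $\chi_1,\dots,\chi_{r_1}$ and those of order $2$
$\chi'_1,\dots,\chi'_{r_2}$. The function
\[
g=\prod_{s=1}^{r_1}\frac{(\chi_s-i)(\chi_s+1)(\chi_s+i)}{\pi^3}\
\prod_{s=1}^{r_2}\frac{\chi'_s+1}{\pi}
\]
belongs to $\cA$. It vanishes outside $0$, and $g(0)=2^m/\pi^{3r_1+r_2}$.
Since $m=2r_1+r_2$, the entry $M(g)_{11}=\pi^{-m}g(0)$ is a unit times
$\pi^{-r_1}$. Hence $r_1=0$.

b) Now $X=V$. Regard the coordinate $x_s$ as a function with integer values
$0,1$. For the character $\chi=(-1)^{x_s}$ we have $1-\chi=2x_s$, and
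$2/\pi=-i\pi$. So $\cA$ contains the functions
\[
\pi x_s,\qquad \pi(1-x_s),\qquad i^{x_s}=1+i\pi x_s .
\]
For $U\subseteq\{1,\dots,m\}$ let $V_U=\{x\in V:x_s=0\mbox{ for }s\notin U\}$.
For any $a_0,\dots,a_m\in Z_4$, the ring $\cA$ contains
\[
g(x)=i^{-a_0-\sum_s a_sx_s}\prod_{s\notin U}\pi(1-x_s).
\]
Put $f=f_j-f_k$. The condition $M(g)_{jk}\in R$ says that
\begin{equation}\label{eq:flat}
\sum_{x\in V_U}i^{\,f(x)-a_0-\sum_s a_sx_s}\equiv0\pmod{\pi^{|U|}} .
\end{equation}
Recall that the sum modulo $2$ of a Boolean function over $V_U$ is the
coefficient of $\prod_{s\in U}x_s$ in its algebraic normal form.

First let $|U|\geq2$ and $a_0=\dots=a_m=0$. Since
$i^a\equiv1+a\pi\pmod{\pi^2}$ and $|V_U|$ is even, (\ref{eq:flat}) shows that
$\sum_{x\in V_U}f(x)$ is even. Thus $f\bmod2$ is affine, and we can choose
$a_0,\dots,a_m$ so that
\[
f(x)=a_0+\sum_sa_sx_s+2h(x)
\]
for a Boolean function $h$.

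Now let $|U|\geq3$ and use these $a_s$. The left side of (\ref{eq:flat})
equals $2^{|U|}-2w$, where $w$ is the number of ones of $h$ on $V_U$. A
rational integer divisible by $\pi^3$ is divisible by $4$, so $w$ is even.
Hence $h$ has degree at most $2$, and $f$ has the form (\ref{eq:anf}). \qed
\end{pf*}

\begin{rem}
The ring $\mathbb Z[i][\pi x_1,\dots,\pi x_m]$ that appears in the proof is
the Barnes--Wall lattice, and the last step is a case of the known relation
between this lattice and Reed--Muller codes \cite{For}.
\end{rem}

\begin{rem}
The standard basis and the $n$ bases $\{i^{f_j}\chi/\sqrt n\}_\chi$ form a
complete set of mutually unbiased bases of $\mathbb C^n$. By
Theorem~\ref{th:main}, every complete set of this form is equivalent to one
obtained from a symplectic spread. The analogous statement in dimension $3^m$
is false \cite{Kan12}.
\end{rem}

\section{The nonexistence of codes outside the construction}

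In this section and the next two, $m\geq3$ is odd, $n=2^m$ and $N=2n$.

\begin{thm}\label{th:cosets}
Let $\cK$ be an $(n,4n^2,n-\sqrt{n/2})_4$-code, not necessarily linear, that
is a union of cosets of a linear $(n,4n,n)_4$-code $\cH'$. Then $\cH'$ is
equivalent to $\cH^{0,m}$, and $\cK$ is equivalent to $\cK(\Sigma)$ for a
symmetric spread set $\Sigma$.
\end{thm}

\begin{pf}
By Lemma~\ref{lem:had}, after a monomial map we have $\cH'=\cH^{r_1,r_2}$. Let
$f_1,\dots,f_n$ represent the cosets in $\cK$, and let $f=f_j-f_k$ with
$j\neq k$. For every $a\in Z_4$ and every homomorphism $\lambda:X\to Z_4$, the
word $f+\lambda+a$ is a difference of two distinct codewords. Hence
\[
\mathrm{Re}\bigl(i^a\sigma(f+\lambda)\bigr)\leq\sqrt{n/2},\qquad a=0,1,2,3,
\]
and so $|\sigma(f+\lambda)|^2\leq n$. By Parseval's identity, the sum of these
$n$ squares is $n^2$. Therefore $f$ is bent. By Theorem~\ref{th:main},
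$r_1=0$ and the functions $f_j-f_1$ are quadratic. Their forms make up a
symmetric spread set $\Sigma$, and $\cK-f_1=\cK(\Sigma)$. \qed
\end{pf}

\begin{thm}\label{th:linear}
{\rm a)} Each $Z_4$-linear Kerdock-like code of length $N$ is equivalent to
$K(S)$ for a commutative presemifield $S$ of order $N/2$.\\
{\rm b)} Each $Z_4$-linear Preparata-like code of length $N$ is equivalent to
$P(S)$ for a commutative presemifield $S$ of order $N/2$.
\end{thm}

\begin{pf}
Let $\cK$ be linear with $\phi(\cK)$ Kerdock-like. By Lemma~\ref{lem:dual}\,b),
Theorem~\ref{th:cosets} applies. Taking $f_1=0$ in its proof, we see that a
monomial map takes $\cK$ to a code $\cK(\Sigma)$. This code is linear, so
$\Sigma=\Sigma(S)$ for some $S$. Part b) follows from
Lemma~\ref{lem:dual}\,a), because monomial maps preserve duality. \qed
\end{pf}

Every $Z_2Z_4$-additive Preparata-like code is $Z_4$-linear \cite{BPRZ}, so
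part b) covers the additive codes too. The nonlinear result has the following
consequence for Boolean bent functions. We write $\RM(1,m)$ for the code of
affine Boolean functions in $m$ variables; note that
$\phi(\cH)=\RM(1,m+1)$ on $V\times Z_2$.

\begin{cor}\label{cor:binary}
Let $g_1=0,g_2,\dots,g_n$ be Boolean functions in $m+1$ variables with bent
pairwise sums. If, for one vector $e\neq0$, all the functions
$g_j(w+e)+g_j(w)$ are affine, then all $g_j$ have degree at most $2$.
\end{cor}

\begin{pf}
Choose coordinates with $e=(0,1)\in V\times Z_2$, and write $g_j=\phi(f_j)$.
The hypothesis says that $f_j\bmod2$ is affine. Adding ${\bf 1}$ to a word $c$
adds the function $(x,y)\mapsto(c(x)\bmod 2)+y$ to $\phi(c)$, and adding
$2\,u\cdot x$ adds $u\cdot x$. Hence $\phi(f_j+\cH)=g_j+\RM(1,m+1)$. The union
of these cosets has minimum distance $(N-\sqrt N)/2$. As in the proof of
Theorem~\ref{th:cosets}, each $f_j$ has the form (\ref{eq:anf}). Finally,
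$\phi(f)(x,y)\equiv\binom{f(x)}2+yf(x)\pmod2$, and this has degree at most $2$
when $f$ has the form (\ref{eq:anf}). \qed
\end{pf}

We do not know whether the hypothesis on $e$ can be removed.

\section{The nonequivalence of the codes $K(S)$}

Presemifields $S=(V,\circ)$ and $S'=(V,\circ')$ are {\it isotopic} if
$L(x\circ'y)=Tx\circ T'y$ for some linear bijections $L,T,T'$. Commutative
presemifields of even order that are isotopic admit an isotopy with $T'=T$
\cite[Corollary~2.7]{CH}. Thus $S$ and $S'$ are isotopic if and only if
\begin{equation}\label{eq:isot}
\Sigma(S')=\{B(Tx,Ty):B\in\Sigma(S)\}
\end{equation}
for a linear bijection $T$. Every commutative presemifield is isotopic to a
commutative {\it semifield}, that is, to one with an identity element.

For a linear functional $\ell:V\to Z_2$, define the {\it twist} $S_\ell$ of
$S$ by
\[
x\circ_\ell y=x\circ y+\ell(x)\,(y\circ y)+\ell(y)\,(x\circ x).
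\]
When $S$ is a field and $\ell$ is the trace, this is Knuth's binary
presemifield \cite{Kn1}.

\begin{prop}\label{pr:quat}
{\rm a)} Every twist $S_\ell$ is a commutative presemifield.\\
{\rm b)} The quaternary codes $\cK(S)$ and $\cK(S')$ are equivalent if and
only if $S'$ is isotopic to a twist of $S$.
\end{prop}

\begin{pf}
a) Let $f$ be quadratic. By (\ref{eq:res}),
\[
(-1)^{\ell(x)}f(x)=f(x)+2\ell(x)\bigl(f(0)+B_f(x,x)\bigr).
\]
This is a quadratic function with the form
$B_f(x,y)+\ell(x)B_f(y,y)+\ell(y)B_f(x,x)$. So multiplication by $(-1)^\ell$
fixes $\cH$ and maps $\cK(S)$ onto the set of all quadratic functions with the
forms $b\cdot(x\circ_\ell y)$, $b\in V$. This set has the same parameters as
$\cK(S)$. By the first part of the proof of Theorem~\ref{th:cosets}, its $n$
forms have nondegenerate differences. Hence $S_\ell$ is a presemifield, and
the set is $\cK(S_\ell)$.

b) The ``if'' part follows from the above and (\ref{eq:isot}). Conversely, let
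the monomial map $f\mapsto(\varepsilon f)\circ\theta$ take $\cK(S)$ to
$\cK(S')$. Here $\varepsilon:V\to\{\pm1\}$, $\theta$ is a permutation of $V$,
and $\circ$ denotes composition. The map preserves weights, so it fixes $\cH$
by Proposition~\ref{pr:constr}\,a). Applying it to the words $2\,u\cdot x$, we
see that $\theta$ is affine, with linear part $T$, say. Applying it to
${\bf 1}$, we see that $\varepsilon\in\cH$, so that
$\varepsilon=\pm(-1)^\ell$ for a linear $\ell$. Therefore
$\Sigma(S')=\{B(Tx,Ty):B\in\Sigma(S_\ell)\}$. \qed
\end{pf}

An equivalence between the binary codes need not respect the pairs. To deal
with this we use the following fact.

\begin{prop}\label{pr:res}
{\rm a)} The reduction of $\cK(S)$ modulo $2$ is $\RM(1,m)$.\\
{\rm b)} The reduction of $\cP(S)$ modulo $2$ is the extended Hamming code
$\RM(1,m)^\perp$.
\end{prop}

\begin{pf}
The map $x\mapsto x\circ x$ is additive and injective, hence bijective. So a)
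follows from (\ref{eq:res}). By a), a word $2z$ lies in $\cP(S)$ if and only
if $z\in\RM(1,m)^\perp$. Since $2\,\RM(1,m)\subset\cK(S)$, the reduction of
$\cP(S)$ is contained in $\RM(1,m)^\perp$. It is the whole of this code,
because $|\cP(S)|=(2^n/2n)^2=|\RM(1,m)^\perp|^2$. \qed
\end{pf}

\begin{thm}\label{th:eqK}
The codes $K(S)$ and $K(S')$ are equivalent if and only if $S'$ is isotopic to
a twist of $S$.
\end{thm}

\begin{pf}
By Lemma~\ref{lem:pairs} and Proposition~\ref{pr:quat}, it is enough to show
that if the codes are equivalent, then some equivalence takes pairs to pairs.

The quaternary translations act transitively on $K(S')$, so we may assume that
the equivalence is a permutation $\rho$ of $W=V\times Z_2$. In both codes the
words of weights $0$, $N/2$, $N$ form $\RM(1,m+1)$. Hence $\rho$ is an affine
map of $W$. The pairs are the sets $\{w,w+e\}$, where $e=(0,1)$. Let $e'$ be
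the image of $e$ under the linear part of $\rho$. If $e'=e$, we are done, so
let $e'\neq e$.

Let $\Gamma$ be the group of coordinate permutations of the isometries that
fix $K(S')$. By Lemma~\ref{lem:pairs} and Proposition~\ref{pr:res}\,a), it
contains the maps
\[
w\mapsto w+\lambda(w)e,\qquad
\lambda:W\to Z_2\mbox{ affine},\quad \lambda(w+e)=\lambda(w).
\]
The same holds for $K(S)$. Conjugating by $\rho$, we find that $\Gamma$ also
contains these maps with $e'$ in place of $e$. Choose linear $\lambda,\lambda'$
with $\lambda(e)=\lambda'(e')=0$ and $\lambda(e')=\lambda'(e)=1$. The map
$w\mapsto w+\lambda(w)e$ takes $e'$ to $e+e'$, and $w\mapsto w+\lambda'(w)e'$
takes $e+e'$ to $e$. Follow $\rho$ by the two corresponding isometries of
$K(S')$. The coordinate permutation of the resulting equivalence is affine,
and its linear part fixes $e$. So it takes pairs to pairs. \qed
\end{pf}

\section{The nonequivalence of the codes $P(S)$}

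For $N>16$ the pairs can be recovered from the code $P(S)$ itself. This is in
essence known \cite{BPRZ,Kr17}, and the argument is short.

\begin{prop}\label{pr:span}
If $m\geq5$, then the words of weight $2$ in the linear span of $P(S)$ are
exactly the indicators of the pairs.
\end{prop}

\begin{pf}
For all words $a,b$ we have $\phi(a)+\phi(b)+\phi(a+b)=\phi(2ab)$, where $ab$
is the pointwise product \cite{Z4}. The code $\RM(1,m)^\perp$ contains the
indicators of all affine planes of $V$. Given $x\in V$, choose two planes that
meet only in $x$, and lift their indicators to $a,b\in\cP(S)$ by
Proposition~\ref{pr:res}\,b). Then $\phi(2ab)$ is the indicator of the pair at
$x$.

Conversely, adding the two coordinates in each pair is a linear map that sends
$\phi(c)$ to $c\bmod 2$. It maps the span of $P(S)$ into $\RM(1,m)^\perp$,
which has minimum weight $4$. So a word of weight $2$ in the span is mapped to
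$0$ and is the indicator of a pair. \qed
\end{pf}

\begin{thm}\label{th:eqP}
The codes $P(S)$ and $P(S')$ are equivalent if and only if $S'$ is isotopic to
a twist of $S$.
\end{thm}

\begin{pf}
Two linear quaternary codes are equivalent if and only if their duals are. So
the ``if'' part follows from Proposition~\ref{pr:quat}. For $m=3$ the converse
holds because all presemifields of order $8$ are isotopic \cite{Kn2}. Let
$m\geq5$. As before, we may assume that the equivalence is a coordinate
permutation. It takes pairs to pairs by Proposition~\ref{pr:span}. By
Lemma~\ref{lem:pairs}, the codes $\cP(S)$ and $\cP(S')$ are equivalent, and
Proposition~\ref{pr:quat} applies to their duals. \qed
\end{pf}

Theorems~\ref{th:linear}, \ref{th:eqK} and~\ref{th:eqP} together give the
classification.

\begin{thm}\label{th:count}
If $N=4^k\geq16$, then the maps $S\mapsto K(S)$ and $S\mapsto P(S)$ induce
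bijections between the following three sets:\\
{\rm a)} the commutative presemifields of order $N/2$, up to isotopy and
twisting;\\
{\rm b)} the $Z_4$-linear Kerdock-like codes of length $N$, up to
equivalence;\\
{\rm c)} the $Z_4$-linear Preparata-like codes of length $N$, up to
equivalence.\\
In particular, if there are $s$ isotopy classes of commutative semifields of
order $N/2$, then each of these sets has at least $2s/N$ and at most $s$
elements.
\end{thm}

\begin{rem}
Up to isotopy, the commutative semifields of order $32$ are the field and
Knuth's binary semifield \cite{Kn2,Wal}, and the second is a twist of the
first. So for $N=64$ each of the three sets has one element. The number $s$ is
not known in general.
\end{rem}

\section{Planar functions and projective planes of even order}

Let $m\geq1$ be arbitrary again.

\begin{thm}\label{th:planar}
Every planar function $F$ on $\GF(2^m)$ has the form
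\[
F(x)=\sum_{0\leq j<k<m}a_{jk}\,x^{2^j+2^k}+\sum_{0\leq j<m}a_j\,x^{2^j}+a
\]
with coefficients in $\GF(2^m)$.
\end{thm}

\begin{pf}
Identify $\GF(2^m)$ with $V$, and let $\Tr$ be the absolute trace. For each
$b\in\GF(2^m)$ choose a quadratic function $Q_b:V\to Z_4$ with the form
$\Tr(bxy)$, taking $Q_0=0$. Put
\[
f_b(x)=Q_b(x)+2\,\Tr(bF(x)).
\]
Let $f=f_b-f_c$ with $b\neq c$, and let $a\neq0$. By (\ref{eq:quad}),
\[
f(x+a)-f(x)=\mathrm{const}+2\,\Tr\bigl((b+c)(F(x+a)+F(x)+ax)\bigr).
\]
By (\ref{eq:planar}), the trace on the right is a balanced function of $x$. So
$f$ is bent by (\ref{eq:auto}). Theorem~\ref{th:main} shows that every
$f_b=f_b-f_0$ is quadratic, and hence so is $2\,\Tr(bF)$. This means that
$\Tr\bigl(b(F(x+y)+F(x)+F(y)+F(0))\bigr)$ is bilinear for every $b$. Thus $F$
has algebraic degree at most $2$; equivalently, all exponents in its reduced
polynomial have binary weight at most $2$. \qed
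\end{pf}

An {\it $(n,n,n,1)$ relative difference set} is an $n$-subset $D$ of a group
$G$ of order $n^2$ whose nonzero differences are the elements outside a
subgroup $G_0$ of order $n$, each occurring once. For abelian $G$, the
translates of $D$ and the cosets of $G_0$ are the lines of an affine plane.
Its projective closure is {\it the plane of $D$}.

\begin{thm}\label{th:planes}
Let $n$ be even.\\
{\rm a)} The plane of an $(n,n,n,1)$ relative difference set in an abelian
group is coordinatized by a commutative semifield.\\
{\rm b)} A projective plane of order $n$ with an abelian collineation group of
order $n^2$ is a translation plane or the dual of a translation plane.
\end{thm}

\begin{pf}
a) By Ganley's theorem \cite{Gan}, $n=2^m$, $G\cong Z_4^m$ and $G_0=2G$. By
\cite[Theorem~2.1]{Zhou}, every such difference set is represented by a planar
function $F$ on $\GF(2^m)$. By \cite[Theorem~3.1]{Zhou} (see also
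\cite[Section~4]{PSZ}), its plane is a commutative semifield plane whenever
$F$ has the form given in Theorem~\ref{th:planar}.

b) By the classification of Dembowski and Piper \cite{DP} (see also
\cite{BJS}), a plane of order $n$ with an abelian collineation group of order
$n^2$ is a translation plane, a dual translation plane, or the plane of an
$(n,n,n,1)$ relative difference set in that group. In the last case it is a
semifield plane by a), and semifield planes are translation planes. \qed
\end{pf}

For odd $n$ both parts of Theorem~\ref{th:planes} are false, as the planes of
Coulter and Matthews \cite{CM} show.

\end{document}
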